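\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mS}{\mathcal S}
\newcommand{\mT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\ch}{ch}

\title[Absolute continuity for equations of $p$-Laplace type]{Absolute continuity of $\A$-harmonic measure for equations of $p$-Laplace type with transversally independent coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
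We consider equations $\divv\A(x,\nabla u)=0$ of $p$-Laplace type above a Lipschitz graph in $\R^{n+1}$. The field $\A$ is independent of the transversal variable, merely measurable in the others, and need not be variational. We prove that the Riesz measure of a positive solution vanishing on the boundary is an $A_\infty$ weight, for all $1<p<\infty$ in $\R^2$ and $\R^3$, and in every dimension when $p=2$. For linear equations this is the theorem of Hofmann, Kenig, Mayboroda and Pipher. The main step is a Carleson estimate for the distance from the transversal coordinate to exact solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Dahlberg \cite{Dah}, the harmonic measure of a Lipschitz domain is an $A_\infty$ weight with respect to surface measure. This fails for general linear operators $\divv A\nabla$ with real, bounded, measurable coefficients \cite{CFK}, but it remains true above a Lipschitz graph if $A$ does not depend on the transversal variable. This was shown in \cite{JK} for symmetric $A$, in \cite{KKPT} for non-symmetric $A$ in the plane, and in \cite{HKMP} in general. See \cite{HLM,HLMP} for degenerate and for unbounded coefficients.

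There is a parallel theory for the $p$-Laplacian, in which harmonic measure is replaced by the Riesz measure of a positive solution vanishing on the boundary. The $A_\infty$ property of this measure in Lipschitz domains goes back to Lewis and Nystr\"om \cite{LN}, and was extended to minimizers of homogeneous integrands $f(\nabla u)$ in \cite{AGHLV,ALSV}. These results rest on a Rellich identity. The boundary estimates of \cite{LLN} allow non-variational equations, but assume H\"older continuity in the space variable. As far as we know, the nonlinear counterpart of \cite{KKPT,HKMP}, with measurable coefficients and no variational structure, has remained open even in the plane. It is the subject of this article.

Write points of $\R^{n+1}$ as $(x,t)$ with $x\in\R^n$, and fix $1<p<\infty$. We study real weak solutions of
\begin{equation}\label{eq:main}
\divv\A(x,\nabla u(x,t))=0,
\end{equation}
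where $\A\colon\R^n\times\R^{n+1}\to\R^{n+1}$ is measurable in $x$, of class $C^1$ in $\xi\ne0$, and satisfies $\A(x,s\xi)=|s|^{p-2}s\A(x,\xi)$ for $s\in\R$. We assume that there are $\Lambda\ge1$ and $0<\alpha\le1$ such that the derivative in $\xi$ satisfies
\begin{equation}\label{eq:structure}
\begin{gathered}
|D\A(x,\xi)|\le\Lambda,\qquad D\A(x,\xi)\zeta\cdot\zeta\ge\Lambda^{-1},\\
|D\A(x,\xi)-D\A(x,\xi')|\le\Lambda|\xi-\xi'|^\alpha
\end{gathered}
\end{equation}
for all $x$ and all unit vectors $\xi,\xi',\zeta$. An example is $\A(x,\xi)=a(x)|\xi|^{p-2}(\xi+S(x)\xi)$, where $a$ is bounded above and below by positive constants and $S$ is a bounded antisymmetric matrix with $|p-2|\,\|S\|_\infty<2\sqrt{p-1}$. For $p=2$, all real uniformly elliptic matrices $A(x)$ are included. Our standing assumption on the dimension is
\begin{equation}\label{eq:range}
n\le2\qquad\text{or}\qquad p=2.
\end{equation}

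Let $u$ be a positive solution above a Lipschitz graph which vanishes on an open part of the graph. Extended by zero, $u$ is a subsolution, and $\mu=\divv\A(x,\nabla u)$ is a positive measure on the graph, often called $\A$-harmonic measure. We prove in Theorem \ref{thm:Ainfty} that $\mu$ and surface measure are mutually absolute continuous, and that the density satisfies a scale invariant reverse H\"older inequality. The constants depend only on $n,p,\Lambda,\alpha$ and the Lipschitz constant, and no smallness is required.

The linear theory does not apply. If one writes $\A(x,\nabla u)=A\nabla u$, then $A$ depends on $t$ in an uncontrolled way. The proof in \cite{HKMP} uses the adjoint equation and the solution of the Kato problem \cite{AHLMT}, and we use neither. What we retain from \cite{HKMP} is the role of the tangential equation. It provides exact solutions of the form $t+\varphi(x)$, and we call such a function $\varphi$ a profile.

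The argument has two steps. The first and main one is Theorem \ref{thm:carleson}. It says that on most cubes there is a profile which is small and whose flux is weakly close to a constant, the errors being square summable in the Carleson sense. The difficulty is that profiles cannot be added, so that the right profile has to be found anew on each cube. Moreover, linearizing at a profile produces the weight $(1+|\nabla\varphi|^2)^{(p-2)/2}$, for which we have neither an $A_2$ bound nor a Meyers estimate. The same obstacle is met in nonlinear homogenization, see \cite{CG,KS}. We use three tools.

1. A corona decomposition for profiles, Proposition \ref{prop:corona}. Its packing condition comes from the logarithmic growth of triangular truncation, tested on the Hilbert matrix as in \cite{KwP}.

2. A gain of regularity of the profiles as functions of their mean slope $\theta\in\R^n$, Lemma \ref{lem:slope}. It is obtained by hole filling \cite{Wid} in the variable $\theta$ instead of $x$. When $n\le2$, Sobolev's embedding then controls all slopes at once.

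3. For $p=2$, a sequence of corrections of geometrically decreasing size. Each requires a stopping time for test functions, run inside a previously built corona decomposition whose packing constant may be large. This device was used for linear degenerate systems in \cite{ARR}.

In the second step, Theorem \ref{thm:hopf}, we compare $u$ with these exact solutions through Picone's identity (see \cite{AH} for the $p$-Laplacian). Summing over Whitney regions, and integrating by parts as in \cite{KP}, gives a lower bound for the geometric mean of $u/t$. This is the reverse Jensen inequality for $\mu$. For linear equations, related estimates for the Green function and their link to $A_\infty$ appear in \cite{DLM,BTZ}.

The case $n\ge3$, $p\ne2$ is not covered, and we do not know whether the result holds there.

\section{Preliminaries on monotone fields}

Implicit constants depend only on $n,p,\Lambda,\alpha$ unless otherwise stated. We write $\xi=(\xi_\parallel,\xi_\perp)\in\R^n\times\R$, $e=(0,1)$, and often $\A(\xi)$ for $\A(x,\xi)$. The average of $f$ over $E$ is $\av fE$, and $\|f\|_{r,E}=\av{|f|^r}E^{1/r}$. A cube $Q\subset\R^n$ has centre $x_Q$ and sidelength $\ell(Q)$. We use freely the Caccioppoli and Harnack inequalities, local boundedness, H\"older continuity and the comparison principle for \eqref{eq:main}; see \cite[Chapters 3 and 6]{HKM}.

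\subsection{Algebraic inequalities}

Set $V(\xi)=|\xi|^{(p-2)/2}\xi$ and $d(\xi,\xi')=|V(\xi)-V(\xi')|^2$. The following consequences of \eqref{eq:structure} are standard, see \cite{DE}:
\begin{equation}\label{eq:mono}
\begin{gathered}
(\A(\xi)-\A(\xi'))\cdot(\xi-\xi')\sim d(\xi,\xi')\sim(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|\A(\xi)-\A(\xi')|\lesssim(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|,
\end{gathered}
\end{equation}
and, for $z\ge0$ and $\eps>0$,
\begin{equation}\label{eq:young}
|\A(\xi)-\A(\xi')|\,z\le\eps\,d(\xi,\xi')+C_\eps(|\xi|+z)^{p-2}z^2 .
\end{equation}
If $|\xi|\ge1$ and $z\lesssim1$, the last term may be replaced by $C_\eps|\xi|^pz^2$.

Let $p_-=\min(p,2)$ and $p_+=\max(p,2)$. Suppose that $\xi,\xi'$ are vector fields on a set $E$ with $|\xi|\ge1$ and $\av{|\xi|^p+|\xi'|^p}E\lesssim1$. Then \eqref{eq:mono} and H\"older's inequality give
\begin{equation}\label{eq:dcontrols}
\|\xi-\xi'\|_{p_-,E}+\|\A(\xi)-\A(\xi')\|_{(p_+)',E}\lesssim\av{d(\xi,\xi')}E^{1/2}.
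\end{equation}

\subsection{Profiles}

For $\varphi\in W^{1,p}(Q)$, set
\[
X(\varphi)=(\nabla\varphi,1),\qquad F(\varphi)=\A(x,X(\varphi)),\qquad Z(\varphi)=(X(\varphi),F(\varphi)).
\]
Note that $|X(\varphi)|\ge1$. Indices on $\varphi$ are carried over to $X$, $F$ and $Z$.

\begin{defn}
A \emph{profile} on $Q$ is a function $\varphi\in W^{1,p}(Q)$ with $\divv_xF(\varphi)_\parallel=0$. Equivalently, $t+\varphi(x)$ solves \eqref{eq:main} in $Q\times\R$.
\end{defn}

Let $\Theta=[-1,1]^n$. For $\theta\in\Theta$, the theory of monotone operators gives a unique profile $\varphi_{Q,\theta}\in\theta\cdot x+W_0^{1,p}(Q)$. It satisfies
\begin{equation}\label{eq:profile}
\av{\nabla\varphi_{Q,\theta}}Q=\theta,\qquad \av{|X_{Q,\theta}|^p}Q\lesssim1,\qquad
\av{d(X_{Q,\theta},X_{Q,\theta'})}Q\lesssim|\theta-\theta'|^2 .
\end{equation}
Indeed, dropping the index $Q$, the equation gives $\int F_\theta\cdot X_\theta=\int F_\theta\cdot(\theta,1)$, which yields the second bound. It also gives
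\begin{equation}\label{eq:divcurl}
\int_Q(F_\theta-F_{\theta'})\cdot(X_\theta-X_{\theta'})=\int_Q(F_\theta-F_{\theta'})\cdot(\theta-\theta',0),
\end{equation}
and the third bound follows from \eqref{eq:young}.

\subsection{Review of dyadic martingales}

For $f$ with values in a Hilbert space, let $\Delta_Qf=\sum_{Q'}(\av f{Q'}-\av fQ)1_{Q'}$, the sum being over the dyadic children of $Q$. Let $D_{Q,m}f$ be the sum of $\Delta_{Q'}f$ over the dyadic subcubes $Q'$ of $Q$ with $\ell(Q')=2^{-m}\ell(Q)$. We shall use exponents $r$ with either $r=2$, or $1<r<2$ and $n\le2$. Then $\kappa=1-n(\frac1r-\frac12)$ is positive, and we define the seminorm
\[
[f]_{r,Q}=\Big(\sum_{m\ge0}2^{-\kappa m}\|D_{Q,m}f\|_{r,Q}^2\Big)^{1/2}.
\]
Sums over $Q\subset R$ always run over the dyadic subcubes of $R$. By orthogonality,
\begin{equation}\label{eq:mart}
\|\Delta_Qf\|_{2,Q}\le[f]_{2,Q},\qquad \sum_{Q\subset R}[f]_{2,Q}^2|Q|\le2\int_R|f|^2 .
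\end{equation}

\subsection{A corona decomposition for profiles}

A \emph{stopping rule} on a cube $R_0$ assigns to each dyadic $R\subset R_0$ a family $\ch(R)$ of disjoint proper dyadic subcubes of $R$. Put $\mG_0=\{R_0\}$ and $\mG_{k+1}=\bigcup_{R\in\mG_k}\ch(R)$. The members of $\bigcup_k\mG_k$ are the \emph{stopping cubes}. The \emph{tree} of a stopping cube $R$ consists of the dyadic $Q\subset R$ not contained in a member of $\ch(R)$. The trees partition the dyadic subcubes of $R_0$.

\begin{prop}\label{prop:corona}
Let $\nu$ be a probability measure on $\Theta$ and let $\eps>0$. Suppose that, for each $R$, the cubes $Q\in\ch(R)$ which do not satisfy
\begin{equation}\label{eq:moved}
\int_\Theta|\av{\nabla\varphi_{R,\theta}}Q-\theta|\,d\nu(\theta)\ge\eps
\end{equation}
have total measure at most $|R|/4$. Then the stopping cubes satisfy $\sum|R|\le C_\eps|R_0|$.
\end{prop}

\begin{proof}
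Let $G_k$ be the union of the cubes of $\mG_k$. It suffices to find $N=N(\eps)$ with $|G_N|\le|R_0|/2$, since one can then iterate. Assume that $|R_0|=1$ and $|G_N|>1/2$. All integrals are over $R_0\times\Theta$ with respect to $dx\,d\nu$.

Let $X_k=X_{R,\theta}$ on each $R\in\mG_k$, let $X_k=(\theta,1)$ off $G_k$, and put $F_k=\A(X_k)$. Then $\int(|X_k|^p+|F_k|^{p'})\lesssim1$. Set
\[
g_{km}=\int F_k\cdot(X_m-(\theta,1)).
\]
If $k\le m$, each $R'\in\mG_m$ lies in a cube of $\mG_k$, and $\varphi_{R',\theta}-\theta\cdot x$ is a test function there. Hence $g_{km}=0$. For $k<m$, it follows that
\[
-g_{mk}=\int(F_k-F_m)\cdot(X_k-X_m)\gtrsim\Big(\int|X_k-X_m|\Big)^2,
\]
by \eqref{eq:mono} and \eqref{eq:dcontrols}. The mean of $X_m$ on each $Q\in\mG_{k+1}$ is $(\theta,1)$. If $k<N$, the cubes of $\mG_{k+1}$ satisfying \eqref{eq:moved} have total measure at least $1/4$. Thus $-g_{mk}\gtrsim\eps^2$ for $0\le k<m\le N$.

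The matrix $(\frac1{m-k})_{m\ne k}$ is bounded on $\ell^p$, by M.~Riesz's theorem. Using this at each point $(x,\theta)$, and then H\"older's inequality, we get
\[
\eps^2N\log N\lesssim\Big|\sum_{\substack{0\le k,m\le N\\ k\ne m}}\frac{g_{mk}}{m-k}\Big|\lesssim N .
\]
This bounds $N$ in terms of $\eps$.
\end{proof}

\section{The main Carleson estimate}

\subsection{The main theorem}

For a cube $Q$, let $\beta(Q)$ be the infimum of
\begin{equation}\label{eq:beta}
\ell(Q)^{-1}\|\varphi\|_{2,Q}+\sup_\omega|\av{(F(\varphi)-c)\,\omega}Q|
\end{equation}
over all profiles $\varphi$ on $Q$ and all $c\in\R^{n+1}$. The supremum is over Lipschitz functions $\omega$ which vanish outside $Q$ and satisfy $|\nabla\omega|\le1/\ell(Q)$.

\begin{thm}\label{thm:carleson}
Assume \eqref{eq:range}. For every $K\ge1$ and every cube $Q_0$,
\[
\sum_{Q\subset Q_0}\beta(KQ)^2|Q|\le C_K|Q_0| .
\]
\end{thm}

\subsection{Reduction to martingale differences}

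It is enough to treat $K=1$. Indeed, there are $3^n$ shifted dyadic systems such that every cube lies in a cube of one of these systems of at most six times its sidelength. Also, by restriction, $\beta(Q')\lesssim\beta(R)$ when $Q'\subset R$ have comparable sidelengths.

The next lemma is a form of the multiscale Poincar\'e inequality of \cite{AKM}.

\begin{lem}\label{lem:poincare}
Every profile $\varphi$ on $Q$ satisfies $\beta(Q)\lesssim_r|\av{\nabla\varphi}Q|+[Z(\varphi)]_{r,Q}$.
\end{lem}

\begin{proof}
We may assume that $\ell(Q)=1$ and $\av\varphi Q=0$. By \eqref{eq:range}, $\varphi\in L^2(Q)$ and $H^1(Q)\subset L^{p'}(Q)$. Write $\varphi=\divv G$ with $G\in H^1_0(Q;\R^n)$ and $\|\nabla G\|_2\lesssim\|\varphi\|_2$. Then
\[
\|\varphi\|_2^2=-\int\av{\nabla\varphi}Q\cdot G-\sum_{m\ge0}\int D_{Q,m}\nabla\varphi\cdot G .
\]
The function $D_{Q,m}\nabla\varphi$ has mean zero on dyadic cubes of side $2^{-m}$ and is constant on their children. By Poincar\'e's inequality, the $m$th term is bounded by
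\[
C2^{-m}\|D_{Q,m}\nabla\varphi\|_2\|\nabla G\|_2\lesssim2^{-\kappa m}\|D_{Q,m}\nabla\varphi\|_r\|\varphi\|_2 .
\]
The Cauchy--Schwarz inequality in $m$ gives the bound for $\|\varphi\|_2$. The flux is treated in the same way, with $c=\av FQ$ and $\omega$ in place of $G$.
\end{proof}

\subsection{Dependence of the profiles on the slope}

By \eqref{eq:profile}, the map $\theta\mapsto V(X_{Q,\theta})$ is Lipschitz with values in $L^2(Q)$. So $V(x,\theta):=V(X_{Q,\theta}(x))$ belongs to $L^2(Q;H^1(\Theta))$. For $n=2$ this just fails to give continuity in $\theta$. The following improvement holds for all $n$ and $p$.

\begin{lem}\label{lem:slope}
There is $\gamma\in(0,\frac12)$ such that $\int_Q\|V(x,\cdot)\|_{H^{1+\gamma}(\Theta)}^2\,dx\lesssim|Q|$.
\end{lem}

\begin{proof}
Assume that $|Q|=1$. The norm of $H^{1+\gamma}(\Theta)$ is equivalent to the sum over $i$ of the norms which are $H^{1+\gamma}$ in $\theta_i$ and $L^2$ in the other variables. So we fix all coordinates of $\theta$ but one, call the remaining one $s\in[-1,1]$, and denote $\partial_s$ by a prime. For almost every $x$ we have $V(x,\cdot)\in H^1(-1,1)$, and $\iint|V'|^2\,ds\,dx\lesssim1$.

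We have $X=G_1(V)$ and $F=G_2(V)$, where $G_1(v)=|v|^{2/p-1}v$ and $G_2=\A(x,G_1)$. These maps are homogeneous of degrees $2/p$ and $2/p'$. Their derivatives are locally $\alpha$-H\"older continuous away from $0$, uniformly in $x$, and
\begin{equation}\label{eq:G}
DG_2(v)\zeta\cdot DG_1(v)\zeta\sim|\zeta|^2 .
\end{equation}
For an interval $I\subset[-1,1]$, let $\delta_I$ denote the increment over $I$. Put $\sigma=|V'|/|V|$, and define the following functions of $x$:
\begin{gather*}
v_I=\int_I|V'-\av{V'}I|^2,\qquad m_I=\frac{|\delta_IV|^2}{|I|},\qquad \rho_I=\min\Big(1,\int_I\sigma\Big),\\
D_I=\int_IF'\cdot X'-\frac{\delta_IF\cdot\delta_IX}{|I|}=\int_I(F'-\av{F'}I)\cdot(X'-\av{X'}I).
\end{gather*}
Note that $\int_I|V'|^2=v_I+m_I$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:var}
\int_Qv_I\,dx\lesssim\int_Q\rho_I^{2\alpha}m_I\,dx .
\end{equation}
By \eqref{eq:divcurl}, the quantity $|I|^{-1}\int_Q\delta_IF\cdot\delta_IX\,dx$ is one component of $\int_Q\delta_IF\,dx$, so it is additive in $I$. Divide $I$ into dyadic subintervals $J$ of length tending to $0$. The functions $\sum_J1_J|J|^{-2}\delta_JF\cdot\delta_JX$ converge almost everywhere to $F'\cdot X'$. They are dominated by $C\sum_J1_J|\av{V'}J|^2$, which converges in $L^1(ds\,dx)$. Hence $\int_QD_I\,dx=0$, and it suffices to prove the pointwise inequality
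\[
D_I\ge c\,v_I-C\rho_I^{2\alpha}m_I .
\]

Let $\rho_0\in(0,1)$ be small. If $\rho_I\ge\rho_0$, then \eqref{eq:G} and \eqref{eq:mono} give $D_I\ge c\,v_I-Cm_I$, which is enough. Suppose that $\rho_I<\rho_0$. By homogeneity we may assume that the value $v$ of $V$ at the left endpoint is a unit vector. Then $|V-v|\lesssim\rho_I$ on $I$. Therefore $X'-\av{X'}I$ differs from $DG_1(v)(V'-\av{V'}I)$ by at most $C\rho_I^\alpha(v_I+m_I)^{1/2}$ in $L^2(I)$, and likewise for $F$ and $G_2$. By \eqref{eq:G},
\[
D_I\ge c\,v_I-C\rho_I^{2\alpha}(v_I+m_I),
\]
which gives the claim if $\rho_0$ is small enough.

\emph{Step 2.} For $k\ge0$, let $\mathcal J_k$ be the set of intervals in $[-1,1]$ of length $2^{-k}$ with endpoints in $2^{-k-1}\mathbb Z$. Set
\[
B_k=\sum_{I\in\mathcal J_k}\int_Q\rho_I^{2\alpha}m_I\,dx,\qquad
t_j=\iint_{2^j<\sigma\le2^{j+1}}|V'|^2,\qquad
u_k=\sum_{j\in\mathbb Z}2^{-\alpha|j-k|}t_j .
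\]
We show that
\begin{equation}\label{eq:hole}
\sum_{j\ge k+3}t_j\lesssim B_k\lesssim u_k .
\end{equation}
Fix $x$ and $I\in\mathcal J_k$. If $\rho_I=1$, then $\int_I|V'|^2=v_I+\rho_I^{2\alpha}m_I$. If $\rho_I<1$, then $|V|$ varies by a factor less than $3$ on $I$, so $|\av{V'}I|\le3\cdot2^k|V|$ on $I$. In this case $|V'|\le2|V'-\av{V'}I|$ wherever $\sigma>2^{k+3}$. With \eqref{eq:var}, this proves the first inequality.

For the second, let $\Phi(y)=y^2\min(y^\alpha,y^{-\alpha})$, which is comparable to a convex function, and let $\lambda=\max_I|V|$. Choose an interval $J\subset I$ containing a point where this maximum is attained, with $\int_J\sigma=\rho_I$. Then $|V|\ge\lambda/3$ on $J$, and $|\delta_IV|\le2\rho_I\lambda$. Since $\rho_I$ is the mean of $|I|\sigma1_J$ over $I$, Jensen's inequality gives
\[
\rho_I^{2\alpha}m_I\lesssim\frac{\lambda^2\Phi(\rho_I)}{|I|}\lesssim\frac{\lambda^2}{|I|^2}\int_J\Phi(|I|\sigma)
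\lesssim\int_I|V'|^2\min\big((|I|\sigma)^\alpha,(|I|\sigma)^{-\alpha}\big).
\]
Integrating in $x$ and summing over $I$ yields $B_k\lesssim u_k$.

\emph{Step 3.} Let $U_k=\sum_{l\ge k}u_l$. Then $U_0\lesssim\sum_jt_j\lesssim1$, and by \eqref{eq:hole},
\[
U_k\lesssim u_k+\sum_{j\ge k+3}t_j\lesssim u_k=U_k-U_{k+1}.
\]
So $U_k$ decays geometrically, and $B_k\lesssim2^{-3\gamma k}$ for some $\gamma\in(0,\frac12)$. Two points at distance at most $2^{-k-1}$ lie in a common interval of $\mathcal J_k$. Using \eqref{eq:var} once more,
\[
\int_Q\iint\frac{|V'(s_1)-V'(s_2)|^2}{|s_1-s_2|^{1+2\gamma}}\,ds_1\,ds_2\,dx\lesssim1+\sum_{k\ge0}2^{2\gamma k}B_k\lesssim1 .\qedhere
\]
\end{proof}

\begin{cor}\label{cor:slope}
Let $n\le2$. There are $\gamma'\in(0,\frac12)$ and $1<r<2$ such that, with $\mH=H^{1+\gamma'}(\Theta;\R^{2n+2})$, the function $Z_Q(x)=(Z_{Q,\theta}(x))_{\theta\in\Theta}$ satisfies $\av{\|Z_Q\|_\mH^r}Q\lesssim1$.
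\end{cor}

\begin{proof}
Fix $x$ and put $\lambda=\|V(x,\cdot)\|_{H^{1+\gamma}(\Theta)}\gtrsim1$. Since $n\le2$, we have $\|V\|_{C^\gamma}\lesssim\lambda$. Let $a=\max(2/p,2/p')\in[1,2)$, and choose $0<\tau\le\alpha$ with $a+\tau<2$. As $1\le|V|\lesssim\lambda$, the matrix $DG_i(V)$ has norm at most $C\lambda^{a-1+\tau}$ in $C^{\gamma\tau}(\Theta)$. It is therefore a multiplier of $H^{\gamma'}(\Theta)$ for $\gamma'=\gamma\tau/2$. By the chain rule, $\|G_i(V)\|_{H^{1+\gamma'}}\lesssim\lambda^{a+\tau}$. Take $r=2/(a+\tau)$ and apply Lemma \ref{lem:slope}.
\end{proof}

\subsection{The case $n\le2$}

\begin{proof}[Proof of Theorem \ref{thm:carleson} for $n\le2$]
For $Q\subset R\subset Q_0$, write $m_Q(\theta)=\av{\nabla\varphi_{R,\theta}}Q$. Let $\ch(R)$ consist of the maximal dyadic $Q\subset R$ for which
\[
\av{\|Z_R\|_\mH^r}Q>M\qquad\text{or}\qquad\sup_{\theta\in\Theta}|m_Q(\theta)-\theta|>1 .
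\]
By Corollary \ref{cor:slope}, we can fix $M$ so that the cubes of the first kind have total measure at most $|R|/4$. By maximality, $\av{\|Z_R\|_\mH^r}Q\le2^nM$ for all $Q\in\ch(R)$, so $m_Q$ is bounded in $C^{\gamma'}(\Theta)$. Hence the cubes of the second kind satisfy \eqref{eq:moved}, with $\nu$ normalized Lebesgue measure and $\eps\sim1$. Proposition \ref{prop:corona} gives $\sum|R|\lesssim|Q_0|$ for the stopping cubes.

Let $Q$ be in the tree of $R$. The continuous map $\theta\mapsto\theta-m_Q(\theta)$ sends $\Theta$ into itself. By Brouwer's theorem, $m_Q(\theta)=0$ for some $\theta\in\Theta$. Apply Lemma \ref{lem:poincare} to the restriction of $\varphi_{R,\theta}$ to $Q$. Since point evaluations are uniformly bounded on $\mH$, we obtain $\beta(Q)\lesssim[Z_R]_{r,Q}$, with the seminorm of an $\mH$-valued function. It remains to prove that, for each $m\ge0$,
\begin{equation}\label{eq:tree}
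\sum_{Q\text{ in the tree of }R}\|D_{Q,m}Z_R\|_{r,Q}^2|Q|\lesssim(1+m)|R| .
\end{equation}

Write $Z_R=f_0+f_1$, where $f_1=\sum_{S\in\ch(R)}(Z_R-\av{Z_R}S)1_S$. Then $\|f_0\|_\mH\lesssim1$ almost everywhere, so $f_0$ contributes $O(|R|)$ by orthogonality. Only the cubes $S\subset Q$ with $\ell(S)\ge2^{-m}\ell(Q)$ contribute to $D_{Q,m}f_1$. If they fill the fraction $\vartheta_Q\le1$ of $Q$, then $\|D_{Q,m}f_1\|_{r,Q}^2\lesssim\vartheta_Q^{2/r}\le\vartheta_Q$. Each $S$ is counted for at most $m+1$ cubes $Q$, and \eqref{eq:tree} follows.
\end{proof}

\subsection{The case $p=2$}

Here Sobolev's embedding is not available, and we correct the slope gradually.

\begin{proof}[Proof of Theorem \ref{thm:carleson} for $p=2$]
Fix a smallest scale, and let $\mD$ be the finite family of dyadic subcubes of $Q_0$ down to that scale. No constant will depend on this choice. Let $\delta_j=\delta_0\lambda^j$. The parameters $M\ge1$, $\lambda\le1/2$ and $\delta_0$ will be chosen in this order.

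We construct families $\mT_0\subset\mT_1\subset\dots\subset\mD$ containing $Q_0$, and a profile $\varphi_R^j$ on each $R\in\mT_j$. For any $Q\in\mD$, we let $\varphi_Q^j$ be the profile of the smallest cube of $\mT_j$ containing $Q$. We shall arrange that, for all $Q\in\mD$,
\begin{equation}\label{eq:levels}
|\av{\nabla\varphi_Q^j}Q|\le\delta_j,\qquad \|\nabla\varphi_Q^{j+1}-\nabla\varphi_Q^j\|_{2,Q}\le M\delta_j .
\end{equation}
Set
\[
N_j=\sum_{R\in\mT_j}|R|,\qquad a_j^2=\sum_{Q\in\mD}[Z_Q^j]_{2,Q}^2|Q| .
\]
By Lemma \ref{lem:poincare}, $\beta(Q)\lesssim\delta_j+[Z_Q^j]_{2,Q}$. As $\mD$ is finite and $\delta_j\to0$, it suffices to show that $\sup_ja_j^2\lesssim|Q_0|$.

\emph{Step 1: the first level.} Let $\ch(R)$ consist of the maximal $Q\subset R$ with $|\av{\nabla\varphi_{R,0}}Q|>\delta_0$. Let $\mT_0$ be the set of stopping cubes in $\mD$, and put $\varphi^0_R=\varphi_{R,0}$. Proposition \ref{prop:corona}, with $\nu$ the Dirac mass at $0$, and \eqref{eq:mart} give $a_0^2+N_0\le C_{\delta_0}|Q_0|$.

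\emph{Step 2: linearized profiles.} Suppose that level $i$ has been built, and let $R\in\mT_i$. Let $A_R(x)$ be the tangential $n\times n$ block of $D\A(x,X_R^i(x))$. The linear field $(A_R\xi_\parallel,\xi_\perp)$ satisfies \eqref{eq:structure} on $R$. Its profile on $S\subset R$ with boundary values $\theta\cdot x$ has gradient $Y_S\theta$, for a matrix function $Y_S$. By Meyers' theorem \cite{Mey}, $\|Y_S\|_{q,S}\lesssim1$ for some $q>2$. Let $\ch(S)$ consist of the maximal $Q\subset S$ with
\[
\|Y_S\|_{q,Q}>M_0\qquad\text{or}\qquad|\av{Y_S}Q-I|>1/2,
\]
in the operator norm. For a large constant $M_0$, Proposition \ref{prop:corona} applies to this linear field on $R$, with $\nu$ normalized Lebesgue measure.

Among the resulting stopping cubes, keep those $S\in\mD$ for which $R$ is the smallest cube of $\mT_i$ containing $S$. Let $\mS_i$ be the family obtained as $R$ varies. Then $\sum_{S\in\mS_i}|S|\lesssim N_i$. For $Q\in\mD$, let $Y^i_Q=Y_S$, where $S$ is the smallest cube of $\mS_i$ containing $Q$. Define the matrix function $\dot Z_Q^i$ by
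\[
\dot Z^i_Q\theta=\big((Y^i_Q\theta,0),\ D\A(X_Q^i)(Y^i_Q\theta,0)\big).
\]
By construction and \eqref{eq:mart},
\begin{equation}\label{eq:library}
\|Y_Q^i\|_{q,Q}\le M_0,\qquad|\av{Y_Q^i}Q^{-1}|\le2,\qquad\sum_{Q\in\mD}[\dot Z_Q^i]_{2,Q}^2|Q|\lesssim N_i .
\end{equation}

\emph{Step 3: the next level.} Suppose that the levels up to $j$ have been built, and put $i=\lfloor j/2\rfloor$. For $R\in\mD$, let $\theta_R=-\av{Y_R^i}R^{-1}\av{\nabla\varphi_R^j}R$, so that $|\theta_R|\le2\delta_j$. Let $\psi$ be a function on $R$ with $\nabla\psi=\nabla\varphi_R^j+Y_R^i\theta_R$, and let $\tilde\varphi_R$ be the profile in $\psi+H_0^1(R)$. Then $\av{\nabla\tilde\varphi_R}R=0$.

Consider the linearization error $E=F(\psi)-F_R^j-D\A(X_R^i)(Y_R^i\theta_R,0)$. On the hyperplane $\xi_\perp=1$, the derivative $D\A$ is bounded and $\alpha$-H\"older continuous. Hence
\[
|E|\lesssim\delta_j|Y_R^i|\min(1,z)^\alpha,\qquad z=|\nabla\varphi_R^j-\nabla\varphi_R^i|+|Y_R^i\theta_R| .
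\]
By \eqref{eq:levels} and \eqref{eq:library}, $\|z\|_{2,R}\lesssim M\delta_i$. H\"older's inequality then gives $\|E\|_{2,R}\lesssim\delta_j\min(1,M\delta_i)^\tau$, where $\tau=\min(\alpha,1-2/q)$. The tangential part of $F(\psi)-E$ is divergence free in $R$. Testing with $\tilde\varphi_R-\psi$, we get $\|\nabla\tilde\varphi_R-\nabla\psi\|_{2,R}\lesssim\|E\|_{2,R}$. Thus
\begin{equation}\label{eq:newton}
Z(\tilde\varphi_R)=Z_R^j+\dot Z_R^i\theta_R+E_R,\qquad\|E_R\|_{2,R}\lesssim\delta_j\min(1,M\delta_i)^\tau .
\end{equation}
In particular $\|\nabla\tilde\varphi_R-\nabla\varphi_R^j\|_{2,R}\le C_1\delta_j$, with $C_1\ge1$ independent of $M,\lambda,\delta_0$. We set $M=2C_1$.

Now let $\ch(R)$ consist of the maximal $Q\in\mD$, $Q\subsetneq R$, such that
\[
Q\in\mT_j\cup\mS_i,\quad\text{or}\quad\|\nabla\tilde\varphi_R-\nabla\varphi_R^j\|_{2,Q}>M\delta_j,\quad\text{or}\quad|\av{\nabla\tilde\varphi_R}Q|>\delta_{j+1}.
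\]
Let $\mT_{j+1}$ be the set of stopping cubes generated from $Q_0$, and put $\varphi_R^{j+1}=\tilde\varphi_R$ for $R\in\mT_{j+1}$. If $Q\in\mD$ is in the tree of $R$, then $\varphi_Q^j=\varphi_R^j$ and $\dot Z_Q^i=\dot Z_R^i$. So \eqref{eq:levels} holds at the new level.

\emph{Step 4: the recursion.} In each $R$, the stopping cubes of the second kind have total measure at most $|R|/4$. On a cube $Q$ of the third kind, $\av{\nabla\tilde\varphi_R}Q$ equals the sum of $\Delta_{Q'}\nabla\tilde\varphi_R$ over the cubes $Q'\in\mD$ in the tree of $R$. By orthogonality and \eqref{eq:mart}, the measures of all cubes of the third kind add up to at most $\delta_{j+1}^{-2}a_{j+1}^2$. Since $N_i\le N_j$, we obtain
\[
N_{j+1}\le C_2N_j+4\delta_{j+1}^{-2}a_{j+1}^2,
\]
with $C_2\ge1$ independent of $\lambda$ and $\delta_0$. Choose $\lambda=(4C_2)^{-1/2}$ and put $b_j=\delta_jN_j^{1/2}$. Then
\[
b_{j+1}\le\tfrac12b_j+2a_{j+1}.
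\]
Next, apply the triangle inequality to \eqref{eq:newton}, and use \eqref{eq:library} and \eqref{eq:mart}. This gives
\[
a_{j+1}\le a_j+C\delta_jN_i^{1/2}+C\delta_j\delta_i^\tau N_{j+1}^{1/2}
\le a_j+C_3\lambda^{j-i}b_i+C_3\delta_i^\tau b_{j+1},
\]
with $C_3$ independent of $\delta_0$. Choose $\delta_0$ so that $C_3\delta_0^\tau\le1/4$.

Let $s_j=\max_{l\le j}\max(a_l,b_l/4)$. Then $b_{j+1}\le2s_j+2a_{j+1}$, and so
\[
s_{j+1}\le\frac{1+4C_3\lambda^{j-i}+2C_3\delta_i^\tau}{1-2C_3\delta_i^\tau}\,s_j .
\]
As $i=\lfloor j/2\rfloor$, the product of these factors converges. Hence $\sup_ja_j^2\lesssim s_0^2\lesssim|Q_0|$.
\end{proof}

\section{Lower bounds for positive solutions}

From now on $K=400$. This section is devoted to the following Hopf lemma in geometric mean.

\begin{thm}\label{thm:hopf}
Assume \eqref{eq:range}. Let $Q_0$ be a cube and $u$ a positive solution of \eqref{eq:main} in $KQ_0\times(0,K\ell(Q_0))$. Then, for $0<t\le\ell(Q_0)$,
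\[
\frac1{|Q_0|}\int_{Q_0}\log\frac{u(x,t)}t\,dx\ge\log\frac{u(x_{Q_0},\ell(Q_0))}{\ell(Q_0)}-C .
\]
\end{thm}

\subsection{Small profiles}

\begin{lem}\label{lem:flat}
There is $\eps_0>0$ with the following property. Let $\varphi$ be a profile on $KQ$ and $c\in\R^{n+1}$. Suppose that the expression \eqref{eq:beta} for the cube $KQ$ is at most $\beta\le\eps_0$. Then $|\varphi|\le\ell(Q)/10$ on $100Q$, and
\[
\av{|X|^p}{100Q}\lesssim1,\qquad\av{|X|^p\varphi^2}{100Q}\lesssim\beta^2\ell(Q)^2,\qquad|c|\lesssim1\lesssim c_\perp .
\]
\end{lem}

\begin{proof}
Let $\ell(Q)=1$. The interior estimates for the solution $t+\varphi$ bound $\av{|X|^p}{200Q}$ and a H\"older norm of $\varphi$ on $200Q$. As $\varphi$ is small in $L^2$, it follows that $\sup_{200Q}|\varphi|$ tends to $0$ with $\eps_0$.

Let $\chi$ be a cutoff between $100Q$ and $200Q$, and test the equation with $\chi^p\varphi^3$. Since $F_\parallel\cdot\nabla\varphi=F\cdot X-F_\perp\ge C^{-1}|X|^p-C$, Young's inequality gives
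\[
\int\chi^p|X|^p\varphi^2\lesssim\int\varphi^2(\chi^p+|\varphi\nabla\chi|^p)\lesssim\beta^2 .
\]
Testing with $\chi\varphi$ gives $\int\chi F_\perp=\int\chi F\cdot X+\int\varphi F_\parallel\cdot\nabla\chi\gtrsim1$ if $\eps_0$ is small, because $|X|\ge1$. Finally $|\int\chi F|\lesssim1$ and $|\int\chi(F-c)|\lesssim\beta$, which proves the bounds on $c$.
\end{proof}

\subsection{Whitney regions}

By scaling and Harnack's inequality, we may assume in Theorem \ref{thm:hopf} that $Q_0=[0,1)^n$ and $t=2^{-N}$. Let $\mD$ be the family of dyadic $Q\subset Q_0$ with $\ell(Q)\ge2^{-N}$. No constant below depends on $N$ or $u$.

Take a partition of unity $(\eta_Q)$ of the upper half-space, indexed by all dyadic cubes. We choose it to consist of translates and dilates of one smooth function, with $\eta_Q\ge0$ compactly supported in $2Q\times(\ell(Q)/2,2\ell(Q))$. For a dyadic cube $P$, set
\[
W_P=P\times[\ell(P),2\ell(P)),\qquad U_P=10P\times(\ell(P)/2,4\ell(P)).
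\]
Call $Q$ a \emph{neighbour} of $P$ if the support of $\eta_Q$ meets $U_P$. In that case $\ell(Q)\sim\ell(P)$ and $20P\subset100Q$. Each cube is its own neighbour. If the support of $\eta_Q$ meets $W_P$, then $W_Q\subset U_P$. We only consider cubes $P$ which have a neighbour in $\mD$. Let $\beta_P$ be the maximum of $\beta(KQ)+\ell(Q)$ over the neighbours $Q$ of $P$. By Theorem \ref{thm:carleson},
\begin{equation}\label{eq:betasum}
\sum_P\beta_P^2|P|\lesssim1 .
\end{equation}

Let $\mG=\{Q\in\mD:\beta_Q\le\eps_0\}$. For $Q\in\mG$, choose a profile $\varphi_Q$ on $KQ$ and a vector $c_Q$ for which \eqref{eq:beta} is at most $\beta(KQ)+\ell(Q)$. Lemma \ref{lem:flat} applies to them. Put $h_Q=1/(c_Q)_\perp\sim1$ for $Q\in\mG$, and $h_Q=1$ otherwise.

Call $P$ \emph{regular} if all its neighbours belong to $\mG$. If $P$ has a neighbour outside $\mD$, then $\ell(P)\sim1$, or $\ell(P)\sim2^{-N}$, or $P$ is within distance $C\ell(P)$ of $\partial Q_0$. Together with \eqref{eq:betasum}, this gives
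\begin{equation}\label{eq:irregular}
\sum_{P\text{ irregular}}|P|\lesssim1 .
\end{equation}

Let
\[
L=\log(u/t),\qquad\xi=t\nabla u/u=e+t\nabla L,\qquad L_Q=\av L{W_Q}.
\]
By the inequalities of Harnack and Caccioppoli, $|L-L_P|\lesssim1$ on $U_P$ and $\av{|\xi|^p}{U_P}\lesssim1$. We measure the distance from $u$ to the profiles by
\[
\gamma_Q^2=\beta_Q^2+\av{d(\xi,X_Q)}{U_Q}\lesssim1\quad(Q\in\mG),\qquad\Gamma=\sum_{Q\in\mG}\gamma_Q^2|Q|<\infty .
\]
A quantity is \emph{negligible} if, for each $\eps>0$, its absolute value is at most $\eps\Gamma+C_\eps$. We write $\doteq$ for equality up to negligible quantities. By \eqref{eq:betasum} and \eqref{eq:irregular}, two kinds of sums are negligible: sums of terms $O(\beta_P\gamma_Q|P|)$ over pairs of cubes one of which is a neighbour of the other, and sums of terms $O(|P|)$ over irregular cubes and their neighbours.

Finally, define
\begin{gather*}
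g=\sum_{Q\in\mG}h_Q\eta_QF_Q,\qquad b=\sum_{Q\in\mG}h_Q\eta_Qc_Q,\qquad h=\sum_{Q\in\mG}h_Q\eta_Q,\\
\bar L=\sum_Q\eta_QL_Q,\qquad\bar h=\sum_Q\eta_Q\log h_Q .
\end{gather*}
The last two functions are only used on the regions $W_P$. Since $F_Q$ is divergence free in $(x,t)$, we have $\divv g=\sum_{Q\in\mG}h_Q\nabla\eta_Q\cdot F_Q$. On every $W_P$, we have $|L-\bar L|\lesssim1$, and the derivatives of order $k=1,2$ of $b,h,\bar h,\bar L$ are $O(\ell(P)^{-k})$. These bounds will suffice for irregular cubes. For regular cubes they improve.

\begin{lem}\label{lem:regular}
Let $P$ be regular and $\ell=\ell(P)$.
\begin{enumerate}
\item For each neighbour $Q$ of $P$, we have $\av{d(X_Q,X_P)}{10P}\lesssim\beta_P^2$ and $|c_Q-c_P|+|h_Q-h_P|\lesssim\beta_P$.
\item On $W_P$, the derivatives of order $k=1,2$ of $b,h,\bar h$ are $O(\beta_P\ell^{-k})$, and those of $\bar L$ are $O(\gamma_P\ell^{-k})$.
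\item $\int_{W_P}|\divv g|\,|L-\bar L|\lesssim\beta_P\gamma_P|P|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\chi$ be a cutoff between $10P$ and $20P$, and put $z_Q=|\varphi_Q|/\ell\lesssim1$. Testing both equations with $\chi^{p_+}(\varphi_Q-\varphi_P)$ gives
\[
\int\chi^{p_+}d(X_Q,X_P)\lesssim\int\chi^{p_+}|F_Q-F_P|\,\frac{z_Q+z_P}\chi .
\]
Apply \eqref{eq:young} once with $X_Q$ and $z_Q/\chi$, and once with $X_P$ and $z_P/\chi$. After absorption, the left side is bounded by $C\int_{20P}(|X_Q|^pz_Q^2+|X_P|^pz_P^2)$. This is $O(\beta_P^2|P|)$ by Lemma \ref{lem:flat}. By \eqref{eq:dcontrols}, $\|F_Q-F_P\|_{(p_+)',P}\lesssim\beta_P$. Testing $F_Q-c_Q$ and $F_P-c_P$ against one bump function supported in $P$ gives the bound on $c_Q-c_P$, and hence on $h_Q-h_P$.

(2) The bounds for $b,h,\bar h$ follow from (1) and $\sum\eta_Q=1$. On $U_P$, let $f=L-\varphi_P/t$. Then
\[
t\nabla f=\xi-X_P+(\varphi_P/t)\,e,
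\]
so $\ell\|\nabla f\|_{p_-,U_P}\lesssim\gamma_P$ by \eqref{eq:dcontrols}. Since $\|L-f\|_{1,U_P}\lesssim\beta_P$, Poincar\'e's inequality gives
\[
\|f-L_P\|_{1,U_P}+\|L-L_P\|_{1,U_P}\lesssim\gamma_P .
\]
Thus $|L_Q-L_P|\lesssim\gamma_P$ whenever the support of $\eta_Q$ meets $W_P$. This proves the bounds for $\bar L$, and also $|\bar L-L_P|\lesssim\gamma_P$ on $W_P$.

(3) On $W_P$ we have $\divv g=\sum_Q\nabla\eta_Q\cdot(h_QF_Q-h_PF_P)$. So $|\divv g|\lesssim G(x)/\ell$, where
\[
G=\beta_P|F_P|+\sum_{Q\text{ neighbour of }P}|F_Q-F_P|,\qquad\|G\|_{(p_+)',P}\lesssim\beta_P .
\]
Write $L-\bar L=\varphi_P/t+(f-L_P)+(L_P-\bar L)$. For the first term, \eqref{eq:young}, (1) and Lemma \ref{lem:flat} give $\av{Gz_P}P\lesssim\beta_P^2$. The third term is $O(\gamma_P)$ pointwise. For the second, \eqref{eq:range} implies that $W^{1,p_-}(P)\subset L^{p_+}(P)$, so
\[
\|f(\cdot,t)-L_P\|_{p_+,P}\lesssim\ell\|\nabla_xf(\cdot,t)\|_{p_-,P}+\|f(\cdot,t)-L_P\|_{1,P}.
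\]
The mean of the right side over $\ell<t<2\ell$ is $O(\gamma_P)$. We conclude by H\"older's inequality in $x$, as $G$ does not depend on $t$.
\end{proof}

\subsection{Picone's identity and conclusion}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
Let $Q\in\mG$. On the support of $\eta_Q$, set $\Psi=t+\varphi_Q$ and $s=\varphi_Q/t$, so that $|s|\le1/5$. Put $\zeta=\Psi\nabla u/u=(1+s)\xi$ and
\[
J_Q=F_Q\log\frac u\Psi+\frac1{p-1}\Big(\frac\Psi u\Big)^{p-1}\A(\nabla u).
\]
Both $u$ and $\Psi$ are solutions, and $\nabla\log(u/\Psi)=(\zeta-X_Q)/\Psi$. This gives Picone's identity
\[
\int\nabla\eta_Q\cdot J_Q=\int\frac{\eta_Q}\Psi\,(\A(\zeta)-F_Q)\cdot(\zeta-X_Q).
\]
By the homogeneity of $V$, we have $d(\xi,X_Q)\lesssim d(\zeta,X_Q)+s^2|X_Q|^p$. Hence, by Lemma \ref{lem:flat},
\[
\frac1{\ell(Q)}\int\eta_Q\,d(\xi,X_Q)\lesssim\beta_Q^2|Q|+\int\nabla\eta_Q\cdot J_Q .
\]
If $P$ is regular, then by Lemma \ref{lem:regular}(1), $\gamma_P^2|P|$ is controlled by $\beta_P^2|P|$ and the sum of the left sides over the neighbours of $P$. With \eqref{eq:betasum} and \eqref{eq:irregular}, we obtain
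\begin{equation}\label{eq:coercive}
\Gamma\lesssim1+\mathcal I,\qquad\text{where}\quad\mathcal I=\sum_{Q\in\mG}h_Q\int\nabla\eta_Q\cdot J_Q\ge0 .
\end{equation}

We now compute $\mathcal I$ up to negligible terms. We have
\[
J_Q-F_QL-\frac{\A(\xi)}{p-1}=\A(\xi)\frac{(1+s)^{p-1}-1}{p-1}-F_Q\log(1+s).
\]
Both scalar factors on the right are $s+O(s^2)$. By \eqref{eq:young}, the right side is bounded by
\[
C|s|\,|\A(\xi)-F_Q|+Cs^2|F_Q|\le\eps\,d(\xi,X_Q)+C_\eps s^2|X_Q|^p .
\]
Therefore
\begin{equation}\label{eq:I}
\mathcal I\doteq\int L\divv g+\frac1{p-1}\int\nabla h\cdot\A(\xi).
\end{equation}

By Lemma \ref{lem:regular}(3), $\int L\divv g\doteq\int\bar L\divv g=-\int g\cdot\nabla\bar L$. Next,
\[
\int(g-b)\cdot\nabla\bar L=\sum_{Q\in\mG}h_Q\int(F_Q-c_Q)\cdot\eta_Q\nabla\bar L
\]
is negligible. Indeed, for fixed $t$, the components of $\eta_Q\nabla\bar L$ are multiples of test functions $\omega$ as in \eqref{eq:beta}. If the support of $\eta_Q$ meets only regions $W_P$ with $P$ regular, then by Lemma \ref{lem:regular}(2) the term is $O(\beta_Q\max_P\gamma_P|Q|)$. Otherwise it is $O(|Q|)$. Thus $\int L\divv g\doteq-\int b\cdot\nabla\bar L$.

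Write the last integral in \eqref{eq:I} as $\sum_Q\int\eta_Q\nabla h\cdot\A(\xi)$. The terms whose support meets some $W_P$ with $P$ irregular have a negligible sum. In the others, $Q\in\mG$ and $\nabla h$ is controlled by Lemma \ref{lem:regular}(2). So we may replace $\A(\xi)$ by $F_Q$ using \eqref{eq:dcontrols}, and then $F_Q$ by $c_Q$ using \eqref{eq:beta}. On a regular $W_P$, Lemma \ref{lem:regular}(1) gives $\nabla h=h_P\nabla\bar h+O(\beta_P^2/\ell(P))$ and $b=h_Pc_P+O(\beta_P)$. Hence
\[
\sum_Q\eta_Qc_Q\cdot\nabla h=b\cdot\nabla\bar h+O(\beta_P^2/\ell(P))
\]
there. Altogether,
\[
\mathcal I\doteq-\int b\cdot\nabla H,\qquad H=\bar L-\frac{\bar h}{p-1}.
\]

The field $b$ is smooth and compactly supported. Integrating by parts in $t$ and then in $x$,
\[
\int b_\parallel\cdot\nabla_xH=\int t\,\big((\divv_xb_\parallel)\,\partial_tH-\partial_tb_\parallel\cdot\nabla_xH\big),
\]
which is negligible by Lemma \ref{lem:regular}(2). By the choice of $h_Q$, we have $b_\perp=\sum_{Q\in\mG}\eta_Q$. This function agrees with the indicator of $Q_0\times[2^{-N},1)$ outside the irregular regions $W_P$. Since $H=L+O(1)$, we arrive at
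\[
\mathcal I\doteq-\int_{Q_0}\int_{2^{-N}}^1\partial_tH\,dt\,dx\doteq\int_{Q_0}\big(L(x,2^{-N})-L(x,1)\big)\,dx .
\]
By \eqref{eq:coercive}, the last integral is at least $(c-\eps)\Gamma-C_\eps$ for a fixed $c>0$. Take $\eps=c$. Harnack's inequality at height $1$ finishes the proof.
\end{proof}

\section{Absolute continuity}

\subsection{Formulation and proof}

Let $\psi\colon\R^n\to\R$ be Lipschitz, let $Q^*$ be an open cube, and set
\[
T=\{(x,t):x\in Q^*,\ 0<t-\psi(x)<\ell(Q^*)\}.
\]
Let $u\in W^{1,p}(T)$ be a positive solution of \eqref{eq:main} which tends to $0$ at each point of the graph of $\psi$ over $Q^*$. Its extension by zero is a subsolution. Hence there is a positive Radon measure $\mu$ on $Q^*$ such that
\[
\int_T\A(x,\nabla u)\cdot\nabla\eta=-\int_{Q^*}\eta(x,\psi(x))\,d\mu(x)
\]
for all Lipschitz $\eta$ compactly supported in $\{x\in Q^*,\ |t-\psi(x)|<\ell(Q^*)\}$; see \cite[Chapter 21]{HKM}. Under this projection, surface measure is comparable to $dx$.

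\begin{thm}\label{thm:Ainfty}
Assume \eqref{eq:structure} and \eqref{eq:range}. Then $d\mu=k\,dx$, with $k>0$ almost everywhere in $Q^*$. There are $q>1$ and $C<\infty$, depending only on $n,p,\Lambda,\alpha$ and $\|\nabla\psi\|_\infty$, such that
\[
\|k\|_{q,Q}\le C\av kQ\qquad\text{and}\qquad\av kQ\le C\exp\av{\log k}Q
\]
for all cubes $Q$ with $2KQ\subset Q^*$.
\end{thm}

It is enough to treat $\psi=0$. Indeed, $u(x,t+\psi(x))$ solves \eqref{eq:main} for the field $J^{\mathsf T}\A(x,J\xi)$, where $J(x)\xi=(\xi_\parallel-\xi_\perp\nabla\psi(x),\xi_\perp)$. This field is independent of $t$ and satisfies \eqref{eq:structure} with a new $\Lambda$, and $\mu$ is unchanged.

The following estimate is well known, see \cite{KZ,LLN}. We recall the argument, to make clear that it needs no regularity in $x$.

\begin{lem}\label{lem:measure}
If $\psi=0$ and $2KQ\subset Q^*$, then $\mu(Q)/|Q|\sim\big(u(x_Q,\ell(Q))/\ell(Q)\big)^{p-1}$.
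\end{lem}

\begin{proof}
Normalize so that $\ell(Q)=1$ and $u(x_Q,1)=1$. Carleson's estimate gives $u\lesssim1$ on $4Q\times(0,4)$; its proof in \cite{CFMS} uses only Harnack's inequality and boundary H\"older continuity. By Caccioppoli's inequality, $\nabla u$ is bounded in $L^p(2Q\times(0,2))$. Testing with a cutoff gives $\mu(Q)\lesssim1$.

Let $B$ be the ball of centre $(x_Q,0)$ and radius $1/4$, and let $v$ be the solution in $B$ with $v-u\in W_0^{1,p}(B)$. Then $u\le v\lesssim1$ and $\|\nabla v\|_{p,B}\lesssim1$. By Harnack's inequality, $v\ge c>0$ on $\frac12B$. By boundary H\"older continuity, $u\le c/2$ on $\delta B$ for some $\delta\sim1$. Poincar\'e's inequality gives $\|\nabla v-\nabla u\|_{1,B}\gtrsim1$. Hence, by \eqref{eq:mono} and H\"older's inequality,
\[
1\lesssim\int_Bd(\nabla v,\nabla u)\lesssim-\int_B\A(\nabla u)\cdot\nabla(v-u)\le\mu(Q)\sup_B(v-u)\lesssim\mu(Q).\qedhere
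\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Ainfty}]
Fix $Q$. Let $k_N$ be equal to $\mu(Q')/|Q'|$ on each dyadic $Q'\subset Q$ of side $t_N=2^{-N}\ell(Q)$. By Lemma \ref{lem:measure} and Harnack's inequality,
\begin{equation}\label{eq:kN}
k_N(x)\sim(u(x,t_N)/t_N)^{p-1}.
\end{equation}
Applying Theorem \ref{thm:hopf} and Lemma \ref{lem:measure} to a dyadic $R\subset Q$ with $\ell(R)\ge t_N$, we get
\begin{equation}\label{eq:jensen}
\av{k_N}R=\mu(R)/|R|\lesssim\exp\av{\log k_N}R .
\end{equation}
On smaller dyadic cubes $k_N$ is constant. A weight which satisfies this reverse Jensen inequality on all dyadic subcubes of $Q$ satisfies a reverse H\"older inequality on $Q$, with controlled exponent and constant. This is the dyadic form of \cite{Hru}; see also \cite[Chapter IV]{GR}. Thus $\|k_N\|_{q,Q}\lesssim\mu(Q)/|Q|$, uniformly in $N$.

The martingale $(k_N)$ therefore converges in $L^q(Q)$ and almost everywhere to a density $k$ of $\mu$ on $Q$, and the first inequality follows. Fatou's lemma for $k_N-\log k_N\ge0$ gives $\av{\log k}Q\ge\limsup_N\av{\log k_N}Q$. With \eqref{eq:jensen}, this proves the second inequality. In particular $k>0$ almost everywhere.
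\end{proof}

\subsection{Consequences}

Although the coefficients are only measurable, $u$ vanishes at an exactly linear rate at almost every boundary point.

\begin{cor}
In the setting of Theorem \ref{thm:Ainfty}, let $w(x,t)=u(x,\psi(x)+t)/t$. For almost every $x\in Q^*$,
\[
\liminf_{t\to0}w(x,t)\sim\limsup_{t\to0}w(x,t)\sim k(x)^{1/(p-1)}\in(0,\infty).
\]
Moreover, if $2KQ\subset Q^*$, then
\[
\Big\|\sup_{0<t<\ell(Q)}w(\cdot,t)\Big\|_{q(p-1),Q}\lesssim w(x_Q,\ell(Q)).
\]
The constants have the same dependence as in Theorem \ref{thm:Ainfty}.
\end{cor}

\begin{proof}
Combine \eqref{eq:kN} and Harnack's inequality with the convergence of $(k_N)$ and Doob's maximal inequality in $L^q$.
\end{proof}

Finally, suppose that $\A(x,\xi)=A(x)\xi$ is linear, and take for $u$ the Green function with a distant pole. Then $\mu$ is the elliptic measure of the adjoint operator, so Theorem \ref{thm:Ainfty} contains the $A_\infty$ theorems of \cite{KKPT,HKMP}.

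\end{document}
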